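# Broué's abelian defect group conjecture for the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 2-block of a finite group with abelian defect groups is splendidly Rickard equivalent to its Brauer correspondent. The equivalence exists over $\mathbb Z_2$, as predicted by Kessar and Linckelmann. The proof rests on a reduction theorem, valid for all primes and arbitrary blocks. The reduction also proves the Kessar–Linckelmann conjecture for all $p$-solvable groups.

## 1. Introduction

Let $\mathcal O$ be a complete discrete valuation ring with residue characteristic $p$, or a field of characteristic $p$. No splitting assumption is made.

**Conjecture** (Broué [Br], Rickard [Ri], Kessar–Linckelmann [KL]). *Let $b$ be a block of $\mathcal OG$ with abelian defect group $D$ and Brauer correspondent $c$. Then there is a Rickard complex between $\mathcal OGb$ and $\mathcal ON_G(D)c$ whose terms are relatively $\Delta D$-projective $p$-permutation bimodules.*

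**Previous results.** Over large coefficient rings, Harris and Linckelmann [HL] proved the conjecture for $p$-solvable groups, and Marcus [Ma] reduced the case of principal blocks to simple groups. For $p=2$, derived equivalences are known for principal blocks (see [Ma, Ro]) and in the following cases:

- $D$ has rank at most 4 [EL], or is elementary abelian of order 32 [AS];
- $D$ has no direct factor of order 2 [ZZ1];
- the hyperfocal subgroup is a Klein four group [HZZ], or the inertial quotient has prime order [ZZ2].

Over arbitrary $\mathcal O$, the known cases include cyclic defect groups [KL], Klein four defect groups and alternating groups [Hu], and $\mathrm{SL}_2(p^n)$ [HLZ]. Boltje and Yılmaz [BY] obtained partial results for $p$-nilpotent groups. Miller [Mi] strengthened these and treated groups with $G=O_{p',p,p'}(G)$.

**New results.**

**Theorem A.** *The Conjecture holds for $p=2$, for all finite groups, all blocks and all $\mathcal O$.*

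To our knowledge this is new even for derived equivalences over $\overline{\mathbb F}_2$. By [KL, Corollary 1.9], it implies Navarro's Galois refinement of the Alperin–McKay conjecture for all 2-blocks with abelian defect groups.

In §2 we define *good* blocks over $\overline{\mathbb F}_p$. Roughly, a block is good if it has a splendid equivalence with its Brauer correspondent whose isomorphism class is fixed by all relevant group and Galois automorphisms. No cohomological condition is imposed. Good blocks satisfy the Conjecture over every $\mathcal O$.

Call a block of a group $K$ with abelian defect group $D$ *terminal of type $S$* if $K=LD$, where $L$ is a quasisimple normal subgroup such that

$$L/Z(L)\cong S,\qquad C_K(L)=Z(L)\text{ is a }p'\text{-group},\qquad D\cap L\ne1 .$$

**Theorem B.** *Let $p$ be any prime. If every terminal block whose type is a section of $G$ is good, then every block of $G$ with abelian defect groups is good.*

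**Corollary C.** *For every $p$ and every $\mathcal O$, the Conjecture holds for all $p$-solvable groups.*

Indeed, such groups have no non-abelian simple section of order divisible by $p$. We also prove the Conjecture for all inertial blocks (Lemma 3.4). For odd $p$, the general terminal case remains open.

Theorem B uses the classification of finite simple groups only through Schreier's conjecture. The further results needed for Theorem A are stated in §5.

## 2. Good blocks

### 2.1 Conventions and standard facts

Put $k=\overline{\mathbb F}_p$. Blocks are now algebras $B=kGb$, modules are finite-dimensional, and complexes are bounded. We write $\simeq$ for homotopy equivalence and $M\mid N$ for "$M$ is a direct summand of $N$". We view $(kG,kG')$-bimodules as $k[G\times G']$-modules, and $M(U)$ denotes the Brauer quotient. Our general reference is [Li].

A subgroup of $G\times G'$ is *diagonal* if both projections are injective on it. A bimodule is *splendid* if it is a $p$-permutation module that is projective on both sides; its summands then have diagonal vertices. A *splendid equivalence* between blocks $B$ and $B'$ is a complex $X$ of splendid bimodules with $X\otimes_{B'}X^*\simeq B$ and $X^*\otimes_BX\simeq B'$. It satisfies

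$$\operatorname{Hom}_K(X,X[n])=0\quad(n\ne0),\tag{1}$$

where $K$ denotes the homotopy category. We discard contractible summands when convenient. Then $X$ is indecomposable, and homotopy equivalences become isomorphisms.

A Morita equivalence is *basic* if its bimodule has an endopermutation source. Basic equivalences are closed under composition. A block is *inertial* if it is basic Morita equivalent to a block with a normal defect group.

We use the following known facts.

**(P1)** [Li] Let $(D,e)$ be a maximal Brauer pair of $B$ with $D$ abelian. Then $E=N_G(D,e)/C_G(D)$ is a $p'$-group. A source idempotent $i$ belonging to $e$ is unique up to conjugacy in $(B^D)^\times$, and $B\mid Bi\otimes_{kD}iB$. The algebra $iBi$ has a $D\times D$-stable basis whose stabilisers have the form $\Delta_\psi P=\{(\psi(u),u):u\in P\}$, with $P\le D$ and $\psi\in E$.

**(P2)** ([Pu1, §19], [BP], [BM, §8]) Let $X$ be a splendid equivalence without contractible summands. The maximal triples $(U,e,e')$ with $eX(U)e'\not\simeq0$ are all conjugate. For each of them, $U$ is the graph of a fusion-preserving isomorphism between defect groups. Identify the defect groups along $U$, and let $i,i'$ be source idempotents belonging to $e,e'$. Then the terms of $X$ are sums of summands of the bimodules $Bi\otimes_{kP}i'B'$, with $P\le D$.

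**(P3)** ([Pu1, §7], [Li, §9.11]) Let $M$ induce a basic Morita equivalence between $B$ and $B'$, and let $D,i,E$ be as in (P1). There are a fusion-preserving identification of $D$ with a defect group of $B'$, a source idempotent $i'$, and an $E$-stable indecomposable endopermutation $kD$-module $V$ with vertex $D$, such that
$$M\mid Bi\otimes_{kD}\operatorname{Ind}_{\Delta D}^{D\times D}(V)\otimes_{kD}i'B'.$$

**(P4)** ([Bo]; see also [BDR, Appendix]) Let $X$ be a complex of $p$-permutation modules. If $X(P)$ has homology only in degree 0 for every $p$-subgroup $P$, then $X$ is homotopy equivalent to a $p$-permutation module in degree 0.

**(P5)** (Clifford theory) Let $N\trianglelefteq\Gamma$, and let $X$ be an indecomposable complex of $kN$-modules. The algebra $\operatorname{End}(\operatorname{Ind}_N^\Gamma X)$ is graded by $\Gamma/N$. Its homogeneous non-units span a nilpotent ideal. The quotient is a twisted group algebra of the stabiliser of $X$ in $\Gamma/N$. In particular, $\operatorname{Ind}_N^\Gamma X$ is indecomposable if $\Gamma/N$ is a $p$-group.

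### 2.2 The functor $\Lambda$

Let $B,B'$ have defect groups $D,D'$ of the same order, and Brauer correspondents $C,C'$. For a splendid $(B,B')$-bimodule $M$, put
$$\Lambda(M)=\bigoplus_U M(U),$$
where $U$ runs over the diagonal subgroups with projections $D$ and $D'$. The group $N_G(D)\times N_{G'}(D')$ acts on this sum and makes it a $(C,C')$-bimodule. We apply $\Lambda$ to complexes termwise. A vertex is *full* if it has order $|D|$.

**Lemma 2.1.**

(a) *If $M$ is indecomposable, then $\Lambda(M)$ is its Green correspondent when its vertex is full, and is zero otherwise.*

(b) *We have $\Lambda(B)\cong C$, and there are natural isomorphisms*
$$\Lambda\Lambda(M)\cong\Lambda(M),\qquad\Lambda(M^*)\cong\Lambda(M)^*,\qquad\Lambda(M\otimes_{B'}M')\cong\Lambda(M)\otimes_{C'}\Lambda(M').$$

*Proof.* Every vertex is conjugate into $D\times D'$. So $\Lambda(M)=0$ unless one of the groups $U$ is a vertex. In that case $\Lambda(M)$ is induced from the $N_{G\times G'}(U)$-module $M(U)$. Its restriction to the normal subgroup $D\times D'$ is a sum of conjugates of $k[(D\times D')/U]$. Hence all its summands have full vertex, and $\Lambda(M)(U)=M(U)$. This proves (a) and the first natural isomorphism. The block $C$ is the Green correspondent of $B$, and Brauer quotients commute with duality.

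By the tensor product formula [BP, §7], the Brauer quotient of $M\otimes_{B'}M'$ at the graph of an isomorphism $\chi$ is naturally
$$\bigoplus M(\Delta_\varphi)\otimes_{kC_{G'}(Q)}M'(\Delta_\psi).$$
Here the sum runs over $G'$-classes of factorisations $\chi=\varphi\psi$ into isomorphisms through a subgroup $Q\le G'$, and $\Delta_\varphi,\Delta_\psi$ are the graphs. In our situation only conjugates of $D'$ contribute. The group $N_{G'}(D')/C_{G'}(D')$ acts freely on the factorisations through $D'$. Summing over $\chi$ gives the last isomorphism. ∎

Thus $\Lambda$ sends splendid equivalences to splendid equivalences.

### 2.3 Symmetries

A *symmetry* of $kG$ is a ring automorphism
$$\gamma:\ \sum\lambda_gg\mapsto\sum\sigma(\lambda_g)\varphi(g),\qquad\sigma\in\operatorname{Aut}(k),\quad\varphi\in\operatorname{Aut}(G).$$
It is a symmetry of $B=kGb$ if it fixes $b$. A subgroup is *$B$-invariant* if all symmetries of $B$ preserve it. Such a subgroup is normal.

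Symmetries $\gamma,\gamma'$ of $kG,kG'$ with the same $\sigma$ define a twist ${}^{(\gamma,\gamma')}X$ of any complex of bimodules. Inner automorphisms do not change its isomorphism class. We may therefore always arrange that a symmetry of $B$ fixes a given maximal Brauer pair.

**Definition.** A block $B$ with defect group $D$ and Brauer correspondent $C$ is *good* if there is a splendid equivalence $X$ between $B$ and $C$ such that

1. $\Lambda(X)\simeq C$;
2. ${}^{(\gamma,\gamma)}X\simeq X$ for every symmetry $\gamma$ of $B$ fixing $D$.

We say that $B$ *reduces to* $B'$ if there is a splendid equivalence $X$ between them such that, for every symmetry $\gamma$ of $B$, some symmetry $\gamma'$ of $B'$ satisfies ${}^{(\gamma,\gamma')}X\simeq X$.

Condition 1 gives
$$X(\Delta D)\simeq kC_G(D)\operatorname{Br}_D(b).\tag{2}$$
So (P2) applies with $U=\Delta D$ and $e=e'$. In particular, the terms of $X$ are relatively $\Delta D$-projective.

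**Lemma 2.2.** *Blocks with a normal defect group are good. A block that reduces to a good block is good.*

*Proof.* For the first claim take $X=B$. For the second, let $X$ be a reduction of $B$ to $B'$, and let $X'$ show that $B'$ is good. By Lemma 2.1, the complex
$$X\otimes_{B'}X'\otimes_{C'}\Lambda(X)^*$$
satisfies condition 1. Given $\gamma$ fixing $D$, choose $\gamma'$ fixing $D'$. Since $\Lambda$ commutes with twisting, each of the three factors is preserved. ∎

### 2.4 Descent

The next argument follows [KL, §6] and [Mi].

**Proposition 2.3.** *Let $kGb_0$ be good, and let $\tilde b$ be the block of $\mathbb Z_pG$ determined by $b_0$. Then the conclusion of the Conjecture holds for every block $b$ of $\mathcal OG$ with $b\tilde b=b$.*

*Proof.* Let $\sigma$ be the Frobenius automorphism of $k$, and let $m$ be the length of the $\sigma$-orbit of $b_0$. The blocks $b_0$, $\tilde b$ and $b$ have a common defect group $D$.

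Let $X$ show that $kGb_0$ is good. Since $\sigma^m$ is a symmetry, $\tilde X=\bigoplus_{j<m}{}^{\sigma^j}X$ is isomorphic to its $\sigma$-twist. So $\tilde X$ has a $\sigma$-semilinear chain automorphism commuting with $G\times N_G(D)$. By Lang's theorem, its fixed points are an $\mathbb F_p$-form of $\tilde X$.

By the Noether–Deuring theorem, this form is a Rickard complex between $\mathbb F_pG\tilde b$ and its Brauer correspondent. Its terms are relatively $\Delta D$-projective $p$-permutation modules, and it satisfies (2). It lifts to $\mathbb Z_p$ by [Ri, Theorem 5.2], whose proof needs no splitting hypothesis (see [HLZ, §2]).

Now extend scalars to $\mathcal O$ and multiply by $b$. This gives an equivalence with one block of $\mathcal ON_G(D)$. By (2), that block is the Brauer correspondent of $b$. ∎

## 3. Reduction lemmas

In this section $B=kGb$ has abelian defect group $D$ and Brauer correspondent $C$.

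The first lemma replaces the usual extension of an equivalence along a $p'$-quotient [Ma]. It places no restriction on $G/N$.

**Lemma 3.1.** *Let $N$ be a $B$-invariant subgroup containing $D$. If $B$ covers a good $G$-stable block $B_0=kNc$, then $B$ is good.*

*Proof.* The group $D$ is a defect group of $B_0$. Put $H=N_G(D)$ and $H_0=N_N(D)$, so that $G=NH$. Let $C_0$ be the Brauer correspondent of $B_0$, and let $X$ show that $B_0$ is good. Put
$$Y=\operatorname{Ind}_{N\times H_0}^{G\times H}X .$$
Defining $\Lambda(Y)$ by the formula of §2.2, we have
$$\Lambda(Y)\cong\operatorname{Ind}_{H_0\times H_0}^{H\times H}\Lambda(X)\simeq\operatorname{Ind}_{H_0\times H_0}^{H\times H}C_0 .$$

*The complexes $X$ and $C_0$ have the same stabiliser in $H\times H$.* The stabiliser of $X$ fixes $\Lambda(X)\simeq C_0$. It contains $\Delta H$, since $H$ acts by symmetries of $B_0$. Suppose that $(h,1)$ fixes $C_0$. Then $\Lambda(hB_0)\cong hC_0\cong\Lambda(B_0)$, so $hB_0\cong B_0$ by Lemma 2.1(a). Hence ${}^{(h,1)}X\cong hB_0\otimes_{B_0}X\cong X$.

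Consider the graded algebra homomorphism $\Lambda:\operatorname{End}(Y)\to\operatorname{End}_K(\Lambda Y)$. It sends homogeneous units to units. It also sends homogeneous non-units to non-units, because the stabilisers agree and non-invertible endomorphisms of $X$ are nilpotent. So it induces an isomorphism of the twisted group algebras in (P5). Therefore $\Lambda$ gives a bijection between the isomorphism classes of indecomposable summands of $Y$ and those of $\operatorname{Ind}C_0$.

Since $D\le H_0$, we have $C\mid\operatorname{Ind}C_0$. Let $\tilde X$ be the corresponding summand of $Y$. As $\Lambda(\tilde X)\simeq C$, it is a complex of $(B,C)$-bimodules. By uniqueness, it is fixed by every symmetry of $B$ fixing $D$.

*The complex $\tilde X$ is an equivalence.* Stability under $\Delta H$ gives $X\otimes_{kH_0}kH_0h\cong kNh\otimes_{kN}X$ for $h\in H$. Hence
$$Y\otimes_{kH}Y^*\simeq(kGc\otimes_{kN}kG)^{\oplus|G:N|}.$$
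On restriction to $N\times N$, the right side is a sum of conjugates of $B_0$. So all its summands have full vertex. Thus $\tilde X\otimes_C\tilde X^*$ is homotopy equivalent to a bimodule $M$ whose summands all have full vertex. Since $\Lambda(M)\cong C\cong\Lambda(B)$, Lemma 2.1(a) gives $M\cong B$.

In the same way, $Y^*\otimes_{kG}Y$ is homotopy equivalent to a sum of copies of $\operatorname{Ind}C_0$, and so $\tilde X^*\otimes_B\tilde X\simeq C$. ∎

Lifting complexes through central $p$-extensions is an idea of Rouquier [Ro]. We also need uniqueness of the lift.

**Lemma 3.2.** *Let $Z$ be a $B$-invariant central $p$-subgroup. If the block $\bar B=B\otimes_{kZ}k$ of $G/Z$ is good, then $B$ is good.*

*Proof.* Take $e,i,E$ as in (P1). Then $j=\operatorname{Br}_D(i)$ is a source idempotent of $C$ belonging to $e$. Bars denote reduction along $kZ\to k$. The block $\bar C$ is the Brauer correspondent of $\bar B$, and $\operatorname{Br}_{\bar D}(\bar i)=\bar j\ne0$.

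Call a $D\times D$-set *admissible* if its stabilisers have the form $\Delta_\psi P$ with $Z\le P$ and $\psi\in E$. Let $\mathcal A$ be the category of summands of the bimodules
$$Bi\otimes_{kD}k\Omega\otimes_{kD}jC,\qquad\Omega\text{ admissible}.$$
This category is $kZ$-linear. Define analogous categories of $(B,B)$-, $(C,B)$- and $(C,C)$-bimodules. By (P1), these categories are preserved by duals and tensor products.

*Claim: for $M,M'\in\mathcal A$, the $kZ$-module $\operatorname{Hom}(M,M')$ is free, with reduction $\operatorname{Hom}(\bar M,\bar M')$.*

We may assume that both modules have the displayed form, and that $M$ comes from $\Omega=(D\times D)/\Delta_\psi P$. Then $\operatorname{Hom}(M,M')=(iM'j)^{\Delta_\psi P}$, and $iM'j$ has an admissible basis.

Suppose that $(z\psi(u),u)$ fixes a basis element, where $z\in Z$. Then $\theta(v)=zv$ for $v=\psi(u)$ and some $\theta\in E$. As $\theta$ fixes $z$ and has order prime to $p$, we get $z=1$. Thus $Z$ permutes the $\Delta_\psi P$-orbits on the basis freely, and orbit sums reduce to orbit sums. This proves the claim. The same proof applies to the other three categories.

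Let $\bar X$ show that $\bar B$ is good. By (P2) and lifting of idempotents, its terms lift to $\mathcal A$. By (1), it lifts to a complex $X$ in $\mathcal A$, uniquely up to isomorphism. To see this, filter $kZ$ by ideals with one-dimensional quotients. At each step, the square of a lifted differential is a chain map of degree 2, and the difference of two lifts is a chain map of degree 1. A null-homotopy corrects the differential in the first case and gives an isomorphism in the second.

Both $X\otimes_CX^*$ and a complex $B\oplus(\text{contractible})$ lift $\bar X\otimes_{\bar C}\bar X^*$. By the same uniqueness argument, they are isomorphic. Likewise $X^*\otimes_BX\simeq C$.

A symmetry fixing $(D,e)$ preserves $\mathcal A$ and $\bar X$, and hence $X$. So $B$ reduces to $C$. ∎

**Lemma 3.3.** *Let $G\trianglelefteq\tilde G$. Suppose that $\tilde B=k\tilde Gb$ is a block with abelian defect group $\tilde D$, and that $\tilde G=G\tilde D$. Let $X$ be a splendid equivalence between $\tilde B$ and its Brauer correspondent, with relatively $\Delta\tilde D$-projective terms. Suppose that every symmetry of $B$, up to an inner automorphism, extends to a symmetry of $\tilde B$ fixing $\tilde D$ and $X$. Then $B$ is good.*

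*Proof.* Put $\tilde H=N_{\tilde G}(\tilde D)$, $H=\tilde H\cap G$ and $c=\operatorname{Br}_{\tilde D}(b)\in kH$. The subgroup $\Gamma=\{(g,h):gG=hG\}$ is normal in $\tilde G\times\tilde H$, and the quotient $T$ is a $p$-group.

Let $I$ be the augmentation ideal of $kT$. The terms of $X$ are relatively $\Gamma$-projective. So the sequence
$$0\to X\otimes_kI\to X\otimes_kkT\to X\to0$$
splits in each degree. For the same reason, a composition series of $I$ gives a degreewise split filtration of $X\otimes_kI$ with all quotients $X$. By (1), $\operatorname{Hom}_K(X,(X\otimes_kI)[1])=0$, so the sequence splits.

Thus $X\mid\operatorname{Ind}\operatorname{Res}_\Gamma X$. By (P5), $X\cong\operatorname{Ind}_\Gamma^{\tilde G\times\tilde H}X_0$ for an indecomposable complex $X_0$.

This makes $X$ graded by $\tilde G/G$. The natural homotopy equivalences $\tilde B\to X\otimes X^*$ and $k\tilde Hc\to X^*\otimes X$ respect the gradings. Their identity components show that $X_0$ restricts to a splendid equivalence between $B$ and $kHc$. So $kHc$ is a block. Its defect group $\tilde D\cap H$ is normal.

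Suppose that $\gamma$ fixes $G$, $\tilde D$ and $X$. Then ${}^{(\gamma,\gamma)}X_0$ is a summand of $\operatorname{Res}_\Gamma X$, so it is isomorphic to ${}^{(1,d)}X_0$ for some $d\in\tilde D$. Conjugation by $d$ is a symmetry of $kHc$. Hence $B$ reduces to $kHc$. ∎

The next lemma makes the construction of Rickard [Ri, §7] and Harris–Linckelmann [HL] compatible with symmetries.

**Lemma 3.4.** *Let $M$ induce a basic Morita equivalence between $B$ and $B'=kG'b'$.*

(a) *Suppose that for every symmetry $\gamma$ of $B$ there is a symmetry $\gamma'$ of $B'$ with ${}^{(\gamma,\gamma')}M\cong M$. Then $B$ reduces to $B'$.*

(b) *If $B'$ has a normal defect group, then $B$ is good. Thus inertial blocks with abelian defect groups are good.*

*Proof.* Take $e,i,E,i',V$ as in (P3).

*A canonical resolution.* For $P<D$, let $Y_P$ be the augmentation complex $k[D/P]\to k$, with $k[D/P]$ in degree 0. Negative tensor powers will mean powers of the dual. By Dade's classification [Da], $V$ is a summand of $H_0(Y)$ for a unique complex
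$$Y=\bigotimes_{P<D}Y_P^{\otimes n_P}$$
subject to the following conditions: $n_P=0$ if $|D/P|=2$, and $n_P\in\{0,1\}$ if $D/P$ is cyclic. By uniqueness, every symmetry of $kD$ that fixes $V$ also fixes $Y$. In particular $E$ fixes $Y$. Each Brauer quotient of $Y$ has homology in a single degree, so $Y^*\otimes_kY$ is split by (P4).

*The complex $X$.* Consider the exact functor
$$T(W)=Bi\otimes_{kD}\operatorname{Ind}_{\Delta D}^{D\times D}(W)\otimes_{kD}i'B'.$$
By (P1) and Mackey's formula, the restriction of $iT(W)i'$ to $\Delta D$ is naturally a sum of modules $\operatorname{Ind}_P^D\operatorname{Res}_P({}^\psi W)$ with $\psi\in E$. By adjunction, $\operatorname{Hom}^\bullet(TY,TY)$ is therefore a sum of complexes $(Y^*\otimes_kY)^P$. Since $Y^*\otimes_kY$ is split, taking homology gives
$$\operatorname{End}_K(TY)\cong\operatorname{End}(T H_0(Y)).$$
Hence $TY$ has a summand $X$ whose only homology is $M$, in degree 0.

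Let $T_2$ be a second functor of this kind, with the same $B,D,i$ and any data on the right. Let $X_2\mid T_2Y$ have homology $M_2$, a Morita bimodule. By (P1), $T(Y)^*\otimes_BT_2(Y)$ is a sum of images of the split complexes $\operatorname{Res}_P(Y^*\otimes_kY)$ under additive functors. Consequently
$$X^*\otimes_BX_2\simeq M^*\otimes_BM_2.\tag{3}$$
Taking $X_2=X$, and arguing symmetrically on the other side, we see that $X$ is a splendid equivalence. If $\gamma$ fixes $(D,e)$ and $V$, then (3) also applies to $X_2={}^{(\gamma,\gamma')}X$.

(a) Let $\gamma$ fix $(D,e)$, and consider the $k[D\times G']$-module $iM$. Identify each of its full vertices with $D$ by the first projection. By (P1), every summand with full vertex has source $V$. Such a summand exists, since $M\mid Bi\otimes_{kD}iM$. As $(\gamma,\gamma')$ fixes $iM$, the symmetry $\gamma$ fixes $V$. Now (3) gives ${}^{(\gamma,\gamma')}X\simeq X$.

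(b) Every simple $B$-module has the form $S=M\otimes_{B'}S'$, where $D$ acts trivially on $S'$. So every indecomposable summand of $iS$ with vertex $D$ is isomorphic to $V$. Such a summand exists, because $S\mid Bi\otimes_{kD}iS$ and $S$ has vertex $D$ [Kn]. Hence every symmetry $\gamma$ fixing $(D,e)$ fixes $V$.

Let $\sigma$ be the field automorphism of $\gamma$. By (3), ${}^{(\gamma,\sigma)}X\simeq X\otimes_{B'}\Theta$, where $\Theta$ is an invertible splendid $(B',{}^\sigma B')$-bimodule. The defect groups are normal, so $\Lambda(\Theta)\cong\Theta$. Therefore $(\gamma,\gamma)$ fixes $X\otimes_{B'}\Lambda(X)^*$, and $B$ reduces to $C$. ∎

**Lemma 3.5.** *Let $N$ be $B$-invariant, and suppose that $B$ covers a $G$-stable block $kNc$ of defect zero. Then $B$ reduces to a block of a central $p'$-extension $G'$ of $G/N$, in which the preimage of $Z(G)N/N$ is central.*

*Proof.* Write $S=kNc=\operatorname{End}_k(V)$. Let $\hat G$ be the group of pairs $(g,s)\in G\times S^\times$ such that $g$ and $s$ induce the same automorphism of $S$ and $\det(s)^{|N|}=1$. This is a central extension of $G$ by a finite group $\mu$ of scalars. It acts on $V$, and it contains $N$ as the normal subgroup $\{(x,xc):x\in N\}$.

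Put $G'=\hat G/N$. Let $\varepsilon\in k\mu$ be the idempotent of the character $\lambda\mapsto\lambda^{-1}$. Fong's equivalence between $kGc$ and $kG'\varepsilon$ is given by the bimodule $V\otimes_kkG'\varepsilon$. This is a summand of $\operatorname{Ind}_{\hat G}^{\hat G\times G'}V$. Since $\operatorname{End}_k(V)=kNc$ is a $p$-permutation module, the equivalence is basic.

Every symmetry of $B$ acts on $S$, $\hat G$ and $G'$, and preserves $V$ and $\varepsilon$. Now apply Lemma 3.4(a). ∎

The last lemma is essentially in [KK].

**Lemma 3.6.** *Let $N\trianglelefteq ND$, and let $c\in kN$ be a block idempotent of $k[ND]$ with abelian defect group $D$. Then $D$ acts on $kNc$ by inner automorphisms.*

*Proof.* Write $c=\operatorname{Tr}_D^{ND}(a)$ with $a\in(kNc)^D$. For $d\in D$, the element $z=\operatorname{Tr}_D^{ND}(ad)$ is central and lies in $kNcd$. Modulo the nilpotent ideal generated by $J(kD)$, we have $\operatorname{Br}_D(z)\equiv\operatorname{Br}_D(c)$. So $z$ is not nilpotent, and is therefore a unit of the block. Then $dz^{-1}\in kNc$ acts as $d$ does. ∎

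## 4. Proof of Theorem B

Let $\mathcal S$ be the set of non-abelian simple groups $S$ such that all terminal blocks of type $S$ are good. Consider groups whose non-abelian simple sections of order divisible by $p$ lie in $\mathcal S$. All groups constructed below stay in this class.

Within this class, choose a block $B=kGb$ with abelian defect group $D$ that is not good, with $|G:O_{p'}(Z(G))|$ minimal. Put $Z=O_{p'}(Z(G))$. The group theory in Steps 1–3 is familiar from work on Morita equivalence classes [EKKS, ZZ1].

**Step 1.** *If $N$ is $B$-invariant, then $B$ covers a unique block $kNc$, and $D\cap N$ is a defect group of it.*

Let $T$ be the stabiliser of a covered block idempotent $c$. Up to an inner automorphism, every symmetry of $B$ fixes $c$. So the Fong–Reynolds bimodule $kGbc$ reduces $B$ to a block of $T$. By minimality, $T=G$. The statement about $D\cap N$ is then standard.

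**Step 2.** *We have $O_p(G)=1$. If $N$ is $B$-invariant, then*
$$DZ\le N\ \Rightarrow\ N=G,\qquad\qquad D\cap N=1\ \Rightarrow\ N\le Z .$$

The two implications follow from minimality and Lemmas 3.1 and 3.5. The first, applied to $C_G(O_p(G))$, shows that $O_p(G)$ is central. Lemma 3.2 then gives $O_p(G)=1$.

**Step 3.** *The structure of $G$.*

By Step 2, the Fitting subgroup is $Z$. Let $N=ZL_1\cdots L_t$ be the generalised Fitting subgroup, with components $L_j$. Then $t\ge1$, since otherwise $G=Z$. Let $c$ and $c_j$ be the block idempotents of $N$ and $L_j$ lying under $b$. The group $Q_j=D\cap L_j$ is a defect group of $c_j$.

The product of those $L_j$ with $Q_j=1$ is $B$-invariant and meets $D$ trivially. So every $Q_j$ is non-trivial. Distinct components meet inside $Z$, and $D$ centralises $Q_j$. Hence $D$ normalises each $L_j$. By Step 2, applied to $\bigcap_jN_G(L_j)$, each $L_j$ is normal in $G$.

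It follows that $G/N$ embeds in $\prod_j\operatorname{Out}(L_j)$, and so is solvable. Take a characteristic series of $G/N$ with $p$- and $p'$-factors. By Step 1, the blocks along this series are stable, so $D$ covers every $p$-factor. Thus $DN/N$ is a Sylow $p$-subgroup of $G/N$. Being abelian, it lies in $O_{p',p}(G/N)$. Step 2 now gives
$$G/N=W\rtimes(DN/N),\qquad W=O_{p'}(G/N).$$

**Step 4.** *We have $G=ND$.*

The idempotent $c$ is a block of $ND$ with defect group $D$. The elements of $G$ acting as inner automorphisms of $kNc$ form a $B$-invariant subgroup. By Lemma 3.6 and Step 2, this subgroup is $G$.

Grade $kGc$ by $G/N$. Let $A$ be the group of homogeneous units that centralise $N$ and have degree in $W$. It is a central extension of $W$ by
$$Z(kNc)^\times=k^\times\times\bigl(1+J(Z(kNc))\bigr).$$
The second factor has $p$-power exponent. So the $p'$-elements of $A$ form a subgroup $A'$, which is an extension of $W$ by $k^\times$.

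Let $\hat W$ consist of the elements of $A'$ that have determinant 1 on the linear span of $A'$. This is a finite $p'$-group mapping onto $W$. It is preserved by all symmetries of $B$, and is centralised by $N$.

Put $G'=\hat W\rtimes ND$. Let $\varepsilon$ be the idempotent of the inclusion character of $\mu=\hat W\cap k^\times$. Multiplication gives an algebra homomorphism
$$kG'\varepsilon c\to kGc .$$
Its image contains $kNc$ and a unit in every degree, so it is onto. Comparing dimensions shows that it is an isomorphism.

Let $B'$ be the block of $G'$ corresponding to $B$. The $(B,B')$-bimodule $B$ is splendid, because $ND$ has $p'$-index in both groups and acts in the usual way on both sides. Symmetries of $B$ fixing $D$ act on the whole construction. So $B$ reduces to $B'$.

Now $\mu\times Z$ is central in $G'$, of index $|G:Z|$. Hence $B'$ is also a minimal counterexample. Step 2 for $B'$ shows that $\hat W\le O_{p'}(G')$ is central. So $D$ centralises $W$, and $ND/N=O_p(G/N)$. Step 2 for $B$ gives $G=ND$.

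**Step 5.** *Separating the components.*

Let $L=L_1\times\dots\times L_t$ and $Q=Q_1\times\dots\times Q_t=D\cap N$. Put
$$G_1=(L\rtimes D)/\{(u^{-1},u):u\in Q\}.$$
The map $Z\times G_1\to G$ is onto, with central $p'$-kernel. It identifies $B$ with $B_1=kG_1(c_1\otimes\dots\otimes c_t)$, compatibly with the symmetries fixing $D$. So $B$ reduces to $B_1$.

Put $K_j=G_1/\prod_{l\ne j}L_l$, and let $D_j$ be the image of $D$ in $K_j$. Then $K_j=L_jD_j$, and $kK_jc_j$ is a block with defect group $D_j$. The subgroup $O_p(K_j)$ centralises $L_j$ and $D_j$, so it is central. The corresponding block of $K_j/O_p(K_j)$ is terminal. By hypothesis and Lemma 3.2, $kK_jc_j$ is good.

Choose complexes $X_j$ showing this as follows. Choose one for each semilinear isomorphism class of triples $(K_j,c_j,D_j)$, and transport it to the other members of the class. By goodness, the result does not depend on the isomorphism used.

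The group $G_1$ embeds in $\tilde G=\prod_jK_j$ and contains $L$. The quotient $\tilde G/L$ is an abelian $p$-group, covered by $\tilde D=\prod_jD_j$. A symmetry of $B_1$ fixing $D$ permutes the triples $(K_j,c_j,D_j)$. It therefore extends to $\tilde G$, and fixes $\tilde D$ and $X_1\otimes_k\dots\otimes_kX_t$.

By Lemma 3.3, $B_1$ is good. Hence $B$ is good, a contradiction. ∎

## 5. The prime 2

Let $p=2$. By Theorem B and Proposition 2.3, it remains to show that all terminal blocks are good.

### 5.1 Model blocks

**Proposition 5.1.** *The following blocks are good:*

(a) *the principal block of $\mathrm{SL}_2(2^n)$, for $n\ge2$;*

(b) *the principal block of $J_1$;*

(c) *every block that is basic Morita equivalent to the principal block of $A_5\times R$, with $R$ an abelian 2-group;*

(d) *every block that is splendidly Morita equivalent to the principal block of ${}^2G_2(3)=\mathrm{SL}_2(8){:}3$.*

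*Proof.* (a) The simple $C$-modules are the $T_\lambda$ with $\lambda\in\mathbb Z/(2^n-1)$. A symmetry $\gamma$ fixing $D$ permutes them by multiplying $\lambda$ by a power of 2.

Okuyama's construction ([Ok]; see [HLZ, §§3–5]) provides the following data.

- Algebras $A_0=B,A_1,\dots,A_{s+1}=C$.
- $(A_t,C)$-bimodules $M_t$ without projective summands that induce stable equivalences, with $M_0=B$ and $M_{s+1}=C$.
- Two-sided tilting complexes $N_t$ for $(A_t,A_{t+1})$, with $N_t\otimes M_{t+1}$ stably isomorphic to $M_t$.

As a complex of left modules, $N_t$ has the same additive closure as a two-term tilting complex
$$\bigoplus_{\lambda\in I_t}P(M_t\otimes_CT_\lambda)\otimes_kP(T_\lambda)^*\longrightarrow M_t.\tag{4}$$
Here $P(-)$ denotes the projective cover, and $2I_t=I_t$.

We construct semilinear Morita self-equivalences $\gamma_t$ of $A_t$ such that $(\gamma_t,\gamma)$ fixes $M_t$, starting from $\gamma_0=\gamma$. Such a $\gamma_t$ preserves both terms of (4). A two-term tilting complex is determined by its terms [AIR, Theorem 5.5], so $\gamma_t$ preserves (4) as a complex of left modules. Hence $\gamma_{t+1}=N_t^{-1}\gamma_tN_t$ is a Morita equivalence. The pair $(\gamma_{t+1},\gamma)$ fixes $M_{t+1}$ stably, and therefore up to isomorphism.

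Since $M_{s+1}=C$, we get $\gamma_{s+1}\cong\gamma$. So $(\gamma,\gamma)$ fixes $X=N_0\otimes\dots\otimes N_s$ in the derived category of bimodules.

The complex $X$ is stably isomorphic to $M_0$. We may therefore represent it by a complex whose terms are projective bimodules, apart from a summand $M_0$ in degree 0. Then (P4) gives $X\otimes_CX^*\simeq B$ and $X^*\otimes_B{}^{(\gamma,\gamma)}X\simeq C$ for all $\gamma$. Thus $B$ reduces to $C$.

(b) Gollan and Okuyama constructed a splendid equivalence with the Brauer correspondent. The construction is carried out over $\mathbb F_2$ in [CR, §6.2]. Since $\operatorname{Out}(J_1)=1$, it is fixed by all symmetries.

(c), (d) Let $G'$ be $A_5\times R$ or ${}^2G_2(3)$, with principal block $B'$ and Sylow normaliser $N=D\rtimes E$. Let $M$ give the Morita equivalence from $B$ to $B'$. For a symmetry $\gamma$ of $B$ with field automorphism $\sigma$, put
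$$\Theta=M^*\otimes_B{}^{(\gamma,\sigma)}M .$$
This is a basic self-equivalence of $B'$.

In case (d), $\Theta$ has trivial source. In case (c), $\Theta\otimes_{B'}k$ is a simple module with endopermutation source. The two non-trivial simple modules have vertex $D$ and two-dimensional sources. Endopermutation sources have odd dimension, so $\Theta\otimes_{B'}k\cong k$. If $V$ is a source of $\Theta$, it follows that $k\mid\operatorname{Ind}_D^{G'}V$. Hence $V=k$ in this case too.

A vertex of $\Theta$ is the graph of an element of $N_{\operatorname{Aut}(D)}(E)$. This group is $S_3\times\operatorname{Aut}(R)$ in (c), and $7{:}3$ in (d). In both cases it is induced by automorphisms of $G'$. After twisting by such an automorphism, we may assume that the vertex is $\Delta D$.

Then $\Lambda(\Theta)=\operatorname{Ind}_{\Delta N}^{N\times N}\lambda$ for a simple $kE$-module $\lambda$. This bimodule is invertible, so $\dim\lambda=1$.

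In (c), we have $k\cong\Theta\otimes_{B'}k\mid\operatorname{Ind}_N^{G'}\lambda$. So $\lambda$ is trivial, and $\Theta\cong B'$. By Lemma 3.4(a), $B$ reduces to $B'$. The block $B'$ is good by (a) and Lemma 3.2.

In (d), $\lambda$ extends to $G'$, and $\Theta$ is tensoring with this extension. Regard $B'$ as a block of $G'\times C_3$ lying over a faithful character of $C_3$. Then $\Theta$ and $\sigma$ are both induced by symmetries, so $B$ reduces to this block by Lemma 3.4(a). This block is good by (a) and Lemma 3.1. ∎

A block with Klein four defect groups is basic Morita equivalent to $kC_2^2$, to $kA_4$, or to the principal block of $A_5$ [Li2]. Together with Lemma 3.4(b), this gives the following.

**Corollary 5.2.** *A block is good if it is basic Morita equivalent to $B_1\otimes_kkR$, where $B_1$ has Klein four defect groups and $R$ is an abelian 2-group.*

From now on, $B=kKc$ is terminal, with $K=LD$ and $Q=D\cap L$. Here $c$ is a block idempotent of $kL$. We may factor out the kernel of $Z(L)$ on $B$.

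Nilpotency of blocks is preserved, in both directions, by extensions of 2-power index and by central 2-quotients. Nilpotent blocks are inertial. So we may assume that $kLc$ is not nilpotent.

### 5.2 The non-generic groups

Suppose that $L/Z(L)$ is alternating, sporadic, of Lie type in characteristic 2, or a Ree group ${}^2G_2(q)$, or that $L$ is an exceptional cover.

The 2-blocks of these groups with abelian defect groups are determined in the proof of [EKKS, Theorem 6.1]; for the sporadic groups see also [La]. A non-nilpotent one is among the following:

- the principal block of $\mathrm{SL}_2(2^n)$, $J_1$ or ${}^2G_2(q)$;
- the block of $Co_3$ with defect group $C_2^3$;
- a block with Klein four defect groups.

We claim that $K=L$. Recall that $D$ centralises $Q$. By Lemma 3.6, it also fixes every character of $kLc$.

The groups $J_1$, $Co_3$ and ${}^2G_2(q)$ have no outer automorphism of even order. No outer automorphism of $\mathrm{SL}_2(2^n)$ centralises a Sylow 2-subgroup. For Klein four blocks we argue as follows, using [At].

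- There are none for the other groups in characteristic 2, or for the odd covers of $A_6$ and $\mathrm{PSU}_4(3)$. In these groups every block of positive defect has full defect.
- For the remaining triple covers, the outer automorphism inverts the centre. So it moves every faithful block.
- For $A_n$, the block has weight 2. The covering block of $S_n$ has defect group $D_8$.
- The sporadic simple groups with an outer automorphism and a Klein four block are $M_{12}$, $J_2$, $HS$ and $Fi_{24}'$. In the first three, the outer automorphism swaps two characters of the block, of degree 16, 224 and 896 respectively.
- In $Fi_{24}$, the normaliser of $Q$ is $S_4\times(O_8^+(2){:}S_3)$. The first factor fixes every block of $C_L(Q)$ and induces an involution on $Q$. So the covering block has non-abelian defect groups.

This proves the claim. The blocks of $Co_3$ and ${}^2G_2(q)$ with defect group $C_2^3$ are splendidly Morita equivalent to the principal block of ${}^2G_2(3)$ [KMN, §1]. So $B$ is good by §5.1.

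### 5.3 Groups of Lie type in odd characteristic

In the remaining case, $L$ is a quotient of $G=\mathbf G^F$. Here $\mathbf G$ is simple and simply connected, and $F$ is a Frobenius map over $\mathbb F_q$ with $q$ odd. We show that $B$ is inertial or is covered by Corollary 5.2. The analysis follows [EKKS, §5], but we must also control sources and the action of $D$.

Each 2-block is labelled by a semisimple element $s$ of odd order in the dual group. It is *isolated* if $C^\circ(s)$ lies in no proper Levi subgroup. We use three results.

**(L1)** ([BR]; [BDR, §3, and Theorem 7.7 with its proof]) Let $\mathbf H$ be connected reductive, and let $\mathbf M$ be an $F$-stable Levi subgroup whose dual contains $C_{\mathbf H^*}(s)$. The Deligne–Lusztig complex $X$ is a splendid equivalence between the sums of blocks of $\mathbf H^F$ and $\mathbf M^F$ labelled by $s$. It has these properties.

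- Corresponding blocks share a defect group and a fusion system.
- The homology of $X$ lies in one degree. It is a Morita bimodule on which $Z(\mathbf H^F)$ acts equally on both sides.
- $X(U)\simeq0$ unless $U$ is conjugate to some $\Delta P$ with $P\le\mathbf M^F$. Each $X(\Delta P)$ has homology in at most one degree.

**(L2)** ([CE, Theorem 21.14], [En], [KM]; see [EKKS, §5]) Let $H$ be a finite group of simple, simply connected type over $\mathbb F_{q'}$, with $q'$ odd. Let $h$ be an isolated 2-block of $H$. In types $A$–$D$, the block $h$ is principal. If the defect groups of $h$ are abelian modulo $Z(H)$, then one of the following holds:

- $H$ is of exceptional type and $h$ has defect zero;
- $H$ is $\mathrm{SL}_2(q')$ or $E_7(q')$, with $q'\equiv\pm3\pmod8$, and the defect groups are non-abelian of order 8.

In the second case, the corresponding block of the adjoint group also has non-abelian defect groups.

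**(L3)** [Pu2] A block of a normal subgroup that is covered by a nilpotent block is inertial.

**Setup.** Choose a regular embedding $\mathbf G\le\tilde{\mathbf G}$ such that the group $\mathcal D$ of field and graph automorphisms acts on $\tilde G=\tilde{\mathbf G}^F$. In type $A$, take $\tilde{\mathbf G}=\mathrm{GL}_n$. Put
$$Z=O_2(Z(G)),\qquad\tilde Z=O_2(Z(\tilde G)),\qquad A=(\tilde G\rtimes\mathcal D)/\tilde Z .$$
The group $A$ maps onto $\operatorname{Aut}(G/Z)$ with kernel of odd order [GLS, §2.5]. So $D$ lifts isomorphically to $A$, compatibly with the lift of $Q$ to $G/Z$. The group $K$ is then a quotient of $(G/Z)D$ by a subgroup of odd order. We only seek the basic Morita class of $B$, so we may assume that $L=G/Z$ and $K\le A$.

Let $b$ be the block of $G$ dominating $c$. Its defect group $\hat Q$ is the preimage of $Q$, so $[\hat Q,\hat Q]\le Z$. Let $\tilde b$ be a block of $\tilde G$ covering $b$, with label $\tilde s$. Let $\tilde{\mathbf M}$ be dual to the smallest Levi subgroup containing the connected group $C(\tilde s)$.

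By (L1), $\tilde b$ corresponds to an isolated block $\tilde m$ of $\tilde{\mathbf M}^F$. After conjugation, their common defect group $\tilde Q$ satisfies $\tilde Q\cap G=\hat Q$. Write
$$[\tilde{\mathbf M},\tilde{\mathbf M}]^F=H_1\times\dots\times H_r ,$$
with each $H_j$ of simple, simply connected type. Then $\tilde m$ covers isolated blocks $h_j$ of $H_j$ with defect groups $\hat Q\cap H_j$. So (L2) applies to each $h_j$.

**Case 1: every $h_j$ has defect zero.** Then $\tilde Q$ embeds in an abelian quotient of $\tilde{\mathbf M}^F$. So $\tilde m$, and hence $\tilde b$, is nilpotent. We follow an argument from [ZZ1, §3].

Let $\tilde L/L$ be the odd part of the abelian group $(\tilde G/\tilde Z)/L$. The blocks of $\tilde L$ covering $c$ differ by linear characters, and all are nilpotent. Since $\operatorname{Br}_D(c)\ne0$, one of them, say $f$, is $D$-stable with $\operatorname{Br}_D(f)\operatorname{Br}_D(c)\ne0$. Then $f$ is a nilpotent block of $\tilde LD$. Comparing orders shows that its defect group is $D$.

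Put $J=L\,N_{\tilde LD}(D)$, so that $K\trianglelefteq J$. Let $f'$ be the block of $J$ with the same Brauer correspondent as $f$. It has abelian defect group and trivial inertial quotient, so it is nilpotent. It covers $B$, since $\operatorname{Br}_D(f'c)\ne0$. By (L3), $B$ is inertial, and hence good.

**Case 2: some $h_j$, say $h_1$, has positive defect.** Then $H_1$ is $E_7(q)$ or $\mathrm{SL}_2(q^t)$, and its central involution $z$ lies in $[\hat Q,\hat Q]\le Z$. The congruence in (L2) shows that $t$ is odd and that $q$ is not a square. So $K/L$ involves only diagonal and graph automorphisms.

If $H_1=E_7(q)$, then $G=H_1$ and $|Q|=4$. The last sentence of (L2) gives $K=L$, and Corollary 5.2 applies.

Now let $H_1=\mathrm{SL}_2(q^t)$. Choose simple roots for which $\tilde{\mathbf M}$ is standard. Then $z=\prod\alpha^\vee(-1)$, the product being over the $t$ simple roots belonging to $H_1$. Such expressions are unique, because $\mathbf G$ is simply connected.

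*Type $A_{n-1}$.* Write $\tilde G=\mathrm{GL}_n^\epsilon(q)$. Since $z=-1$, we have $n=2t$ and $\tilde{\mathbf M}^F=\mathrm{GL}_2^\epsilon(q^t)$. The index of $H_1$ in $\tilde{\mathbf M}^F\cap G$ is the odd number $(q^t-\epsilon)/(q-\epsilon)$. So $Q$ is a Klein four group.

The eigenvalues of $\tilde s$ form one orbit $\Omega$ of length $t$ under $\lambda\mapsto\lambda^{\epsilon q}$. Suppose that $t>1$ and that $b$ is fixed by a graph automorphism times an inner-diagonal one. Then $\Omega^{-1}=\zeta\Omega$ for a scalar $\zeta$ of odd order dividing $q-\epsilon$. The orbit $\zeta^{1/2}\Omega$ is closed under inversion, has odd size, and consists of elements of odd order. So it contains 1, and $t=1$, a contradiction.

If $K\ne L$, it follows that $K$ is normal of odd index in $\tilde G/\tilde Z$. Then $D\cong\tilde Q/\tilde Z$ maps onto a Sylow 2-subgroup of $\mathrm{PGL}_2(q^t)$, which is non-abelian. So $K=L$, and Corollary 5.2 applies.

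*The other types.* Since $Z\ne1$, the type is $B$, $C$, $D$ or $E_7$, and $Z(\mathbf G)$ is a 2-group.

We first show that $r=1$. A further factor whose block has defect zero would be $E_6$ inside $E_7$, which leaves no room for $H_1$. Any other further factor contributes a second involution of $Z$, and this forces type $D_n$.

In type $D_n$, the central involutions are supported on $\{\alpha_{n-1},\alpha_n\}$ and, for $n$ even, on
$$\{\alpha_1,\alpha_3,\dots,\alpha_{n-3},\alpha_{n-1}\}\quad\text{and}\quad\{\alpha_1,\alpha_3,\dots,\alpha_{n-3},\alpha_n\}.$$
The first set has even size, and the other two overlap. So $r=1$ in all cases, and $[\hat Q,\hat Q]=\langle z\rangle$.

In type $D_n$ we also obtain $n=2t$, and the graph automorphism moves $z$. Both $F$ and $D$ fix $z$. So $G$ is untwisted, and $D$ involves no graph automorphism.

Thus in all these types $F$ acts trivially on $Z(\mathbf G)$, and $L\le K\le\mathbf G_{\rm ad}^F$. By Lang's theorem,
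$$K=\mathbf G_1^F/Z_1,\qquad Z_1=Z(\mathbf G_1^F),$$
for a central quotient $\mathbf G_1$ of $\mathbf G$.

Let $s_1$ label the block of $\mathbf G_1^F$ dominating $B$. Its centraliser is connected, since $s_1$ has odd order and $Z(\mathbf G_1)$ is a 2-group. This centraliser is dual to the image $\mathbf M_1$ of $\tilde{\mathbf M}\cap\mathbf G$, a Levi subgroup of type $A_1^t$. By [CE, Theorem 21.14], the only block of $\mathbf M_1^F$ labelled by $s_1$ is the principal block twisted by a linear character. Its defect group is a Sylow 2-subgroup $S$ of $\mathbf M_1^F$.

Let $X$ be the complex of (L1) for $\mathbf G_1$ and $\mathbf M_1$, and let $M$ be its homology.

*The bimodule $M$ has an endopermutation source.* Put $Y=\operatorname{Res}_{\Delta S}X$ and $W=\operatorname{Res}_{\Delta S}M$. Inflate both to $\mathbf G_1^F\times S$ along the second projection. By (L1), the degree of the homology of $X(U)$ depends only on the second projection of $U$. So all Brauer quotients of $X\otimes_kY^*$ and of $Y\otimes_kY^*$ have homology only in degree 0.

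By (P4), $M\otimes_kW^*$ and $W\otimes_kW^*$ are 2-permutation modules. The second has a trivial summand, since $X(\Delta S)$ is not acyclic. Hence, as $\mathbf G_1^F\times S$-modules,
$$M\mid(M\otimes_kW^*)\otimes_kW .$$
As $W$ is an endopermutation module, the assertion follows.

Factoring out $Z_1$ now gives a basic Morita equivalence between $B$ and a linear twist of the principal block of $\bar M=\mathbf M_1^F/Z_1$. The group $\bar M$ has a normal subgroup $\mathrm{PSL}_2(q^t)$ with abelian quotient, and acts on it by inner-diagonal automorphisms. Its Sylow 2-subgroup $S/Z_1\cong D$ is abelian, so these automorphisms are inner. Therefore $\bar M$ is the direct product of $\mathrm{PSL}_2(q^t)$ and an abelian group. Since $q^t\equiv\pm3\pmod8$, Corollary 5.2 applies.

Every terminal 2-block is therefore good. This completes the proof of Theorem A. ∎
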